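\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}

\begin{document}

\title{On the Growth Rate of the Number of Embeddings\\
of Minimally Rigid Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For generic edge lengths, a minimally rigid graph has finitely many
embeddings up to rigid motions. We show that in the plane, for $n\geq4$
vertices, there are at most $4\cdot3^{n-4}$. The best previous bound was
of the order of $3.46^n$. Our bound counts complex embeddings as well,
and for these the base $3$ is optimal: there are graphs with
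$3^{n-o(n)}$ of them. For real embeddings we raise the lower bound from
$2.378^n$ to $2.575^n$.

The upper bound comes from partitions of a graph into two spanning
trees. The lower bounds come from random graphs in the complex case, and
from foldings of a square grid in the real case.

In dimension $d$ we show that the largest number of complex embeddings
grows with base at least $2^{1-d}\binom{2d}{d}\sim2^{d+1}/\sqrt{\pi d}$,
and that this base is correct up to a factor which tends to $1$ as
$d\to\infty$.
\end{abstract}

\section{Introduction}

The subject of this paper is the number of ways to place the vertices of
a graph in $d$-space when its edge lengths are prescribed. Edges may
cross, placements related by a rigid motion are identified, and mirror
images are counted separately. The question is: {\it how fast can the
number of embeddings of a minimally rigid graph grow with the number of
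vertices?}

Write $R_d(n)$ for the largest number of embeddings in $\R^d$ of a
minimally rigid graph with $n$ vertices and generic edge lengths. Write
$C_d(n)\geq R_d(n)$ for the corresponding number when complex
coordinates are allowed.

\head{Historical Perspective.}
Borcea and Streinu \cite{BS} used the degree of the Cayley-Menger
variety to prove $C_2(n)\leq\binom{2n-4}{n-2}\approx4^n$, and a bound of
the order of $2^{dn}$ in dimension $d$. Bartzos, Emiris and Schicho
\cite{BES} expressed the multihomogeneous B\'ezout bound as a number of
graph orientations. Estimates for that number brought the planar base
down to $3.78$ in \cite{BEV}, and then to $3.4641\ldots$ in the work of
Bartzos, Emiris and Tzamos \cite{BET}. In dimension $d$ their base is
$\bigl(2\binom{2d}{d}\bigr)^{1/2}$, which is of the order of
$2^d/d^{1/4}$.

Lower bounds have been obtained by gluing copies of a small graph. The
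fan of Desargues graphs in \cite{BS} gives the base
$12^{1/3}=2.28\ldots$. (The value $2.88$ in the preprint was corrected in
the published version.) Computer searches have raised this to $2.378$
for real embeddings \cite{BELT} and to $2.599$ for complex ones
\cite{Gra}.

Closest to our planar upper bound are the recursion of Capco et al.\
\cite{Capco} and the work of Clarke et al.\ \cite{Clarke}. The latter
express the number of complex embeddings as an intersection of two
tropical linear spaces, and bound it by the number of spanning trees
without broken circuits.

\head{Techniques and Results.}
We intersect a linear space with a reciprocal linear space in a product
of projective lines, one for each {\em edge}. The intersection number
counts partitions of the edges into two spanning trees. Such partitions
obey a three-term recursion, which is the source of the number $3$.

\begin{theorem}\label{plane}
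For generic edge lengths, a Laman graph with $n\geq4$ vertices has at
most $4\cdot3^{n-4}$ planar embeddings, real or complex, up to rigid
motions. For complex embeddings the base is best possible:
$$\lim_{n\to\infty}C_2(n)^{1/n}=3.$$
\end{theorem}

The same recursion describes the three ways in which a rhombus can open
or fold. From it we obtain graphs with many real embeddings.

\begin{theorem}\label{real}
Let $\mathsf G=0.9159\ldots$ be Catalan's constant. Then
$$\liminf_{n\to\infty}R_2(n)^{1/n}\geq
\tfrac14e^{8\mathsf G/\pi}=2.5758\ldots$$
\end{theorem}

The lower bound in Theorem \ref{plane} is proved by averaging over
graphs which are almost $4$-regular, and the argument applies in every
dimension. Put
$$b_d=2^{1-d}\binom{2d}{d},\qquad\mbox{so that}\quad
b_2=3,\quad b_3=5,\quad b_d\sim\frac{2^{d+1}}{\sqrt{\pi d}}.$$

\begin{theorem}\label{general}
There are numbers $\eps_d\to0$ such that, for every $d\geq2$,
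$$b_d\leq\liminf_{n\to\infty}C_d(n)^{1/n}
\leq\limsup_{n\to\infty}C_d(n)^{1/n}\leq(1+\eps_d)\,b_d.$$
\end{theorem}

\head{Future Perspectives and Open Questions.}
We have not determined the growth rate of $R_2(n)$; we only place it
between $2.575$ and $3$. By Theorem \ref{plane}, any further reduction
of the base must distinguish real solutions from complex ones. The exact
complex rate for a fixed $d\geq3$ also remains open. For $d=3$ it lies
between our $5$ and the $6.32\ldots$ of \cite{BET}.

\section{Definitions and Preliminaries}

This section fixes the way embeddings are counted, and records two
standard tools.

\head{Counting Solutions.}
Let $f:\C^m\to\C^m$ be a polynomial map. A solution of $f(p)=\lambda$ is
{\it regular} if $\det Df(p)\neq0$. For generic $\lambda$ all solutions
are regular, and their number is the {\it degree} $\deg f$, which is zero
if $\det Df\equiv0$. Regular solutions persist when $\lambda$ is
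perturbed, so there are never more than $\deg f$ of them. The change of
variables formula gives, for measurable $\phi\geq0$,
\begin{equation}\label{area}
\int_{\C^m}|\det Df(p)|^2\,\phi(f(p))\,dp
=\deg f\cdot\int_{\C^m}\phi(\lambda)\,d\lambda .
\end{equation}

\head{B\'ezout's Inequality} (\cite{Ful}, Section 12.2). Suppose a
connected algebraic group acts transitively on a complex projective
variety $W$. If closed subsets have pure codimensions adding up to
$\dim W$, then the number of isolated points of their intersection is at
most their intersection number.

\head{Minimally Rigid Graphs.}
For $z\in\C^d$ put $q(z)=\sum z_i^2$. Let $G$ be a graph on the vertices
$1,\dots,n$, where $n>d$, with $dn-\binom{d+1}{2}$ edges. We remove the
rigid motions by requiring
\begin{equation}\label{slice}
p_i\in\mathrm{span}({\bf e}_1,\dots,{\bf e}_{i-1}),\qquad 1\leq i\leq d.
\end{equation}
On this subspace, $f_G(p)=(q(p_u-p_v))_{uv\in E}$ is a map between
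spaces of equal dimension. The graph is {\it minimally rigid} if
$\deg f_G>0$. In that case it is simple and all its degrees are at least
$d$. For $d=2$ these are the {\it Laman graphs}: those with $2n-3$ edges
in which any $k\geq2$ vertices span at most $2k-3$ edges.

The motions which remain after (\ref{slice}) are the $2^{d-1}$
coordinate sign changes of determinant one. The number of complex
embeddings of $G$ is therefore $c_d(G)=2^{1-d}\deg f_G$ (cf.\
\cite{DG}). Real embeddings are counted in the same way.

\head{Pinned Systems.}
A {\it pinned system} is a multigraph with a set $A$ of {\it free}
vertices, a set of {\it pinned} vertices at given positions, and $d|A|$
edges. The squared edge lengths define a map
$f:(\C^d)^A\to\C^{d|A|}$.

We call the points $o_0=0,\ o_1={\bf e}_1,\dots,o_d={\bf e}_d$ the
{\it anchors}. For every $p\in\C^d$ the vectors $p-o_i$ span $\C^d$.

\begin{lemma}\label{unpin}
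Suppose a pinned system with $N$ vertices has $s\geq1$ regular solutions
for some choice of lengths. Then $C_d(n)\geq s$ for all $n\geq N+d+1$.
If the pins and these solutions are real, then $R_d(n)\geq s$.
\end{lemma}

\begin{proof}
By adding isolated pinned vertices we may assume $n=N+d+1$. Add a
complete graph on $d+1$ new vertices, numbered first and placed at the
anchors. Join each pinned vertex $u$ to $d$ anchors for which the
vectors $p_u-o_i$ form a basis. For the resulting graph $G$, the
Jacobian of $f_G$ at each given solution is block triangular with
invertible diagonal blocks. So $G$ is minimally rigid and has $s$
non-congruent regular embeddings. These persist for nearby generic
lengths, and real ones remain real.
\end{proof}

\head{The Quadric.}
The map $p\mapsto Z(p)=(1,p,q(p))$ identifies $\C^d$ with a dense open
subset of the smooth quadric
$$Q=\{(s:z:t)\ :\ q(z)=st\}\subset\PP^{d+1}.$$
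The bilinear form of $Q$ satisfies
$\langle Z(p),Z(p')\rangle=-\frac12q(p-p')$.

\section{Pairs of Spanning Trees}\label{trees}

For a multigraph $\Gamma$, let $T(\Gamma)$ be the number of ways to
color its edges red and blue so that both colors form spanning trees.

\begin{prop}\label{treebound}
Consider a pinned system in dimension two, and let $\Gamma$ be obtained
from it by identifying all pinned vertices. Then $\deg f\leq T(\Gamma)$.
\end{prop}

\begin{proof}
Assume $\deg f>0$, so that $\Gamma$ is connected. Let $k$ be the number
of free vertices, and let $E$ be the set of $2k$ edges, oriented
arbitrarily. As in \cite{Capco}, use the coordinates
$x=z_1+iz_2$, $y=z_1-iz_2$. The equations become
$$(x_u-x_v)(y_u-y_v)=\lambda_{uv},\qquad uv\in E,$$
where we take the $\lambda_e$ generic and nonzero.

The vectors $(x_u-x_v)_{uv\in E}$ fill a $k$-dimensional affine subspace
of $\C^E$, which they parametrize injectively. Let $X$ be its closure in
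$(\PP^1)^E$. Do the same with $y$, apply the automorphism
$t_e\mapsto\lambda_e/t_e$ of $(\PP^1)^E$, and call the result $Y$. The
solutions correspond to the points of $X\cap Y$ in the open set
$(\C^*)^E$. There are finitely many, so they are isolated in $X\cap Y$.
Hence $\deg f\leq[X]\cdot[Y]$.

For a $k$-set $B\subset E$, let $\deg_BX$ be the degree of the
projection $X\to(\PP^1)^B$. In the parameters $x$ this projection is an
affine map, whose linear part is a square submatrix of the incidence
matrix of $\Gamma$. So $\deg_BX$ is $1$ if $B$ is a spanning tree, and
$0$ otherwise (cf.\ \cite{AB}). The same holds for $Y$. Therefore
$$[X]\cdot[Y]=\sum_B\deg_BX\cdot\deg_{E\setminus B}Y=T(\Gamma).
\qedhere$$
\end{proof}

The rest of this section adapts known facts about the Martin invariant
of $4$-regular graphs. Its relation to spanning tree partitions was
discovered by Panzer and Yeats \cite{PY}. We prove the versions that we
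use.

\begin{lemma}\label{rec}
Let $v$ be a vertex of $\Gamma$ without loops. If $v$ has degree two,
then $T(\Gamma)=2T(\Gamma-v)$. If $v$ has degree three, with neighbors
$a,b,c$ (not necessarily distinct), then
$$T(\Gamma)=T(\Gamma-v+ab)+T(\Gamma-v+ac)+T(\Gamma-v+bc).$$
\end{lemma}

\begin{proof}
Both colors occur at $v$. In the first case $v$ is a leaf of both trees,
and its edges can be colored in two ways. In the second case exactly two
edges, say $va$ and $vb$, have the same color. Replace them by an edge
$ab$ of that color, and delete the leaf edge $vc$ of the other tree.
This operation is reversible.
\end{proof}

\head{Networks.}
A {\it network} $H$ is a multigraph whose vertices are {\it nodes}, of
degree four, and {\it terminals}, of degree one. There are $2s>0$
terminals, of which $s$ are {\it inputs} and $s$ are {\it outputs}. With
$k$ nodes, $H$ has $2k+s$ edges. Let $H^\circ$ be obtained by deleting
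the inputs and their edges, and identifying all the outputs.

To {\it split} a node is to delete it and join its four half-edges in
two pairs. There are three ways to do so. Splitting every node leaves
paths between terminals, together with some number $c$ of closed curves.
Define
$$M(H)=\sum(-2)^c,$$
where the sum runs over those splittings of all the nodes in which every
path joins an input to an output.

\begin{lemma}\label{martin}
(a) If $H$ has a loop, then $M(H)=0$.

(b) If $H_1,H_2,H_3$ are the splittings of a node without loops, then
$M(H)=M(H_1)+M(H_2)+M(H_3)$.

(c) $M(H)\geq T(H^\circ)$.
\end{lemma}

\begin{proof}
At a node with a loop, the three splittings give the same connections,
but one of them creates an extra closed curve. As $1+1-2=0$, we get (a).
Part (b) is immediate, and together they imply $M\geq0$.

We prove (c) by induction on $k$, and may assume $T(H^\circ)>0$. Then
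$H^\circ$ is connected, has no loops, and has exactly $2k$ edges. In
particular no edge of $H$ joins two inputs. If $k=0$, every edge joins an
input to an output, and both sides equal $1$. If $k>0$, some output is
adjacent to a node. Hence some input is adjacent to a node $v$, which has
degree two or three in $H^\circ$. If the degree is three, the splittings
of $v$ give as $H_1^\circ,H_2^\circ,H_3^\circ$ the three graphs of Lemma
\ref{rec}. If it is two, then two of the $H_i^\circ$ equal $H^\circ-v$.
In both cases (c) follows from (b) and Lemma \ref{rec}.
\end{proof}

\section{The Upper Bounds}

\head{Dimension Two.}
Let $\Gamma$ have $k\geq2$ vertices and $T(\Gamma)>0$. Its degrees are at
least two and add up to $4k-4$. So some vertex has degree two or three,
and for $k\leq3$ some vertex has degree two. Lemma \ref{rec} now gives
$$T(\Gamma)\leq4\cdot3^{k-3}\qquad(k\geq3).$$

Given a Laman graph $G$ with $n\geq4$ vertices, pin the ends of one edge
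at the prescribed distance and delete that edge. The resulting system
has degree $c_2(G)$, and its graph $\Gamma$ has $n-1$ vertices. By
Proposition \ref{treebound},
$$c_2(G)\leq4\cdot3^{n-4}.$$
This proves the first assertion of Theorem \ref{plane}.

\head{Example.}
Pinning a triangle of the Desargues graph gives $\Gamma=K_4$, and
$T(K_4)=12$. With the two orientations of the triangle we get the bound
$24$, which is attained \cite{BS}.

\head{Higher Dimensions.}
Let $G$ be minimally rigid in dimension $d$, with $m\leq dn$ edges and
degrees $D_v\geq d$. Put $t_v=\min(v-1,d)$, and let $B$ be the
coefficient of $\prod_vz_v^{t_v}$ in $\prod_{uv\in E}(z_u+z_v)$. We start
from the multihomogeneous bound of \cite{BES}, in the form
\begin{equation}\label{bez}
c_d(G)\leq2^nB.
\end{equation}
To see this, work in $Q^n$, with hyperplane classes $z_v$. The edge $uv$
defines a divisor of class $z_u+z_v$, and (\ref{slice}) imposes $d-t_v$
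hyperplane sections on the factor $v$. On that factor $z_v^d$ has degree
$2$ and $z_v^{d+1}=0$. The intersection number is thus $2^nB$.

For regular graphs, the analogous count of Eulerian orientations is the
subject of Pauling's estimate, studied in \cite{Sch,HIMZ}. A solution for
regular graphs of growing degree is reported in \cite{Bench}. We need an
upper estimate for arbitrary degree sequences.

\begin{prop}\label{larged}
Let $0<\eps<1/2$. For all sufficiently large $d$ there is a constant
$K_d$ such that
$$B\leq K_d\left((1+O(\eps))\,\frac{2^d}{\sqrt{\pi d}}\right)^n,$$
where the constant in $O(\eps)$ is absolute.
\end{prop}

\begin{proof}
Let $S$ be the set of vertices $v>d$ with $D_v<2(1-\eps)d$. Put
$h_v=2\eps$ on $S$ and $h_v=0$ elsewhere. We compute $B$ by Cauchy's
formula on the torus $z_v=e^{h_v}s_v$, $|s_v|=1$, and write $ds$ for the
uniform probability measure. With $a=(h_u-h_v)/2$,
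$$|z_u+z_v|=e^{(h_u+h_v)/2}\sqrt{4\cosh^2a-|s_u-s_v|^2}
\leq2e^{(h_u+h_v)/2}e^{a^2/2}
\exp\Bigl(-\frac{|s_u-s_v|^2}{8\cosh^2\eps}\Bigr).$$
Each $v\in S$ contributes a factor
$e^{h_v(D_v/2-d)}\leq e^{-2\eps^2d}$, and at most $2d|S|$ edges have
$a\neq0$. Hence
\begin{equation}\label{cauchy}
B\leq2^{dn}e^{-\eps^2d|S|}\,\mathcal Z,\qquad
\mathcal Z=\int\exp\Bigl(-\sum_{uv\in E}
\frac{|s_u-s_v|^2}{8\cosh^2\eps}\Bigr)ds.
\end{equation}

Put $y_v=\sqrt{D_v}\,s_v$. Then $\sum_{uv}|s_u-s_v|^2=y^*(I-P)y$, where
the symmetric matrix $P$ has entries $(D_uD_v)^{-1/2}$ on edges and zero
elsewhere. Since $G$ is simple and $D_u\geq d$, we have
$\mathrm{tr}\,P^2\leq n/d$. So the eigenvectors with eigenvalue greater
than $\eps$ span a subspace $W\subset\C^n$ of dimension at most
$n/(\eps^2d)$, and
$$y^*(I-P)y\geq(1-\eps)\,\mathrm{dist}(y,W)^2.$$
The projection of $y$ to $W$ lies in the ball of radius $\sqrt{2dn}$.
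This ball has a $\sqrt{\eps n}$-net $\mathcal N$ with at most
$(1+2\sqrt{2d/\eps})^{2n/(\eps^2d)}$ points, which is less than
$e^{\eps n}$ for large $d$. For every $y$, some $w\in\mathcal N$
satisfies $|y-w|^2\leq\mathrm{dist}(y,W)^2+\eps n$. With
$\beta=(1-\eps)/(8\cosh^2\eps)$ we get
$$\mathcal Z\leq e^{\eps n}\sum_{w\in\mathcal N}\prod_v
\int e^{-\beta|\sqrt{D_v}\,s_v-w_v|^2}ds_v.$$

Consider one factor, and put $r=\sqrt{D_v}$. If $|w_v|\leq r-\sqrt r$,
the factor is at most $e^{-\beta r}$. Otherwise it is at most
$$\frac1{2\pi}\int_{-\pi}^{\pi}
e^{-4\beta r(r-\sqrt r)\sin^2(\theta/2)}d\theta
\ \sim\ \frac1{2r\sqrt{\pi\beta}}\qquad(r\to\infty).$$
For large $d$, every factor is therefore at most
$(1+O(\eps))\sqrt{2/(\pi D_v)}$. For $v>d$ outside $S$ this is at most
$(1+O(\eps))/\sqrt{\pi d}$. Each remaining vertex costs a further factor
of at most $\sqrt2$. On $S$ this is absorbed by $e^{-\eps^2d}$ in
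(\ref{cauchy}), and for $v\leq d$ it is absorbed by $K_d$.
\end{proof}

Together with (\ref{bez}), this proves the upper bound in Theorem
\ref{general}.

\section{Lower Bounds}

We first treat complex embeddings in every dimension, and then real
embeddings in the plane. The two constructions are independent.

\subsection{Complex Embeddings of Random Graphs}

A random $2d$-regular graph has on average about $(b_d/2)^n$ orientations
with all out-degrees $d$, a computation which goes back to Schrijver
\cite{Sch}. A vertex has two positions once its $d$ out-neighbors are
placed, which suggests $b_d^n$ embeddings. The difficulty is that the
B\'ezout number also includes solutions at infinity. We therefore count
with (\ref{area}), which sees only regular solutions.

Fix $d\geq2$ and a small $\eps>0$. We write $X\gtrsim Y$ if
$X\geq e^{-\eps'n}Y$ for all large $n$, where $\eps'$ depends only on $d$
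and $\eps$, and tends to zero with $\eps$.

\head{A Stationary Distribution.}
Let $\rho$ be a continuous probability density on $\C$, supported in
$|\lambda|\leq\eta$. Define
$$\kappa(p_0,\dots,p_d)=
\bigl|\det\bigl(2(p_0-p_1),\dots,2(p_0-p_d)\bigr)\bigr|^2
\prod_{i=1}^d\rho(q(p_0-p_i)).$$
For generic $p_1,\dots,p_d$, the equations $q(p_0-p_i)=\lambda_i$ place
$p_0$ on a line and a quadric, so they have at most two regular
solutions. They have exactly two, even at $\lambda=0$. Indeed, for
$p_i={\bf e}_i$ the solutions are $(t,\dots,t)$ with $dt^2-2t+1=0$, and
the roots are simple. By change of variables,
$\frac12\kappa(\cdot,p_1,\dots,p_d)$ is the density of a uniformly chosen
solution $p_0$, when the $\lambda_i$ are independent with density $\rho$.

\begin{lemma}\label{stat}
There is a positive probability density $\mu$ on $\C^d$ such that, for
small $\eta$, the density
$$\mu_\eta(p_0)=\frac12\int\kappa(p_0,\dots,p_d)
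\prod_{i=1}^d\mu(p_i)\,dp_i$$
satisfies $\|\mu_\eta-\mu\|_1\leq\eps$.
\end{lemma}

\begin{proof}
In coordinates where the form defining $Q$ is a sum of squares, the
compact group $SO(d+2,\R)$ acts transitively on $Q$. Let $\mu$ be the
density on $\C^d$ of the unique invariant probability measure. Take
independent points $p_1,\dots,p_d$ with density $\mu$, and choose $p_0$
uniformly among the two solutions for $\lambda=0$. These are the two
points of $Q$ orthogonal to $Z(p_1),\dots,Z(p_d)$. The group preserves
orthogonality, so the law of $p_0$ is invariant, and equals $\mu$. The
solutions are almost surely regular, so $\mu_\eta\to\mu$ weakly as
$\eta\to0$.

Translating $p_1,\dots,p_d$ by $h$ translates $p_0$ by $h$. Hence
$$\|\mu_\eta(\cdot+h)-\mu_\eta\|_1\leq d\,\|\mu(\cdot+h)-\mu\|_1.$$
So for a continuous probability density $\phi$ supported close enough to
the origin, $\mu_\eta*\phi$ is within $\eps/3$ of $\mu_\eta$ in $L^1$ for
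all $\eta$, and $\mu*\phi$ is within $\eps/3$ of $\mu$. Finally,
$\mu_\eta*\phi\to\mu*\phi$ pointwise, and thus in $L^1$ by Scheff\'e's
lemma.
\end{proof}

Fix such a $\rho$. Divide a large cube $\Omega\subset\C^d$ into small
cubes $X_1,\dots,X_s$, of $\mu$-measures $\mu_1,\dots,\mu_s$. For
$\alpha=(\alpha_0,\dots,\alpha_d)$, let $\kappa_\alpha$ be the infimum of
$\kappa$ on $X_{\alpha_0}\times\cdots\times X_{\alpha_d}$. We can choose
the cubes, and numbers $w_\alpha\geq0$, so that
\begin{equation}\label{weights}
w_\alpha\leq\tfrac12\kappa_\alpha\,\mathrm{vol}(X_{\alpha_0})\,
\mu_{\alpha_1}\cdots\mu_{\alpha_d},\qquad
\sum_{\alpha:\,\alpha_i=j}w_\alpha\leq\mu_j,\qquad
\sum_\alpha w_\alpha\geq1-2\eps,
\end{equation}
for all $0\leq i\leq d$ and all $j$. To do so, start with equality in the
first condition. Since $\kappa$ is continuous, the total is at least
$1-\eps$ for suitable cubes. The second condition then holds for
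$i\geq1$, and it holds for $i=0$ with $\mu_\eta$ in place of $\mu$. By
Lemma \ref{stat}, we can enforce it by removing total weight at most
$\eps$. From now on these data are fixed, and $n\to\infty$.

\head{Averaging over Graphs.}
Put $n_\alpha=\lfloor w_\alpha n\rfloor$ and $N_j=\lceil\mu_jn\rceil$.
Take a set $A$ of $a=\sum n_\alpha$ free vertices. For each $j$, take
$N_j-\sum_{\alpha_0=j}n_\alpha$ further vertices, and pin them at a point
of $X_j$. Since $\sum\mu_j<1$, for large $n$ there are at most $n$
vertices in all, and $a\geq(1-3\eps)n$. Put $m=da$.

As in the configuration model of random graphs, give each vertex $2d$
slots. A {\it pairing} $\omega$ is a set of $m$ disjoint pairs of slots,
and we regard it as a pinned system. The number of pairings is at most
\begin{equation}\label{pairings}
\binom{2dn}{2m}\frac{(2m)!}{2^m\,m!}
\leq\binom{2dn}{2m}2^m\,m!\ \lesssim\ 2^m(dn/e)^m .
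\end{equation}
An {\it orientation} $O$ of $\omega$ selects a tail slot in each pair, so
that every free vertex has exactly $d$ tail slots. If $v_1,\dots,v_d$
denote the out-neighbors of $v$ in $O$, put
$$I(\omega)=\int_{\Omega^A}\sum_O\prod_{v\in A}
\kappa(p_v,p_{v_1},\dots,p_{v_d})\,dp.$$

Call a vertex {\it $g$-bad} if it lies within distance $g$ of a cycle of
length at most $g$. Loops and double edges count as cycles.

\begin{lemma}\label{average}
Fix $g\geq1$ and $\theta>0$. For large $n$ there is a pairing $\omega$
with $I(\omega)\gtrsim b_d^n$ and at most $\theta n$ $g$-bad vertices.
\end{lemma}

\begin{proof}
Choose the $d$ tail slots of each free vertex. Next give each free vertex
$v$ a label $\alpha(v)$, using each $\alpha$ exactly $n_\alpha$ times, and
confine $p_v$ to $X_{\alpha_0(v)}$. Now $X_j$ holds $N_j$ vertices, free
or pinned, and they have at least $dN_j$ slots which are not tails. Pair
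the $i$th tail slot of $v$ with such a slot in $X_{\alpha_i(v)}$. By
(\ref{weights}), the number $r_j$ of slots needed in $X_j$ is at most
$dN_j$. Since $N(N-1)\cdots(N-r+1)\geq(N/e)^r$, the pairs can be chosen
in at least $(dn/e)^m\prod_j\mu_j^{r_j}$ ways.

Different choices give different triples consisting of a pairing, an
orientation and a box in $\Omega^A$. Each triple contributes at least
$\prod_\alpha(\kappa_\alpha\mathrm{vol}(X_{\alpha_0}))^{n_\alpha}$ to
$\sum_\omega I(\omega)$. By (\ref{weights}),
\begin{equation}\label{total}
\sum_\omega I(\omega)\geq
\binom{2d}{d}^a\Bigl(\frac{dn}{e}\Bigr)^m
\frac{a!}{\prod n_\alpha!}\prod_\alpha(2w_\alpha)^{n_\alpha}
\ \gtrsim\ 2^a\binom{2d}{d}^a\Bigl(\frac{dn}{e}\Bigr)^m.
\end{equation}
The last step uses $w_\alpha\geq n_\alpha/n$, Stirling's formula, and
$(a/n)^a\geq e^{-3\eps n}$.

A pairing with more than $\theta n$ bad vertices contains
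$t=\lceil cn\rceil$ disjoint cycles of some common length $\ell\leq g$,
where $c=c(d,g,\theta)>0$, because its degrees are bounded. For each
$\ell$, the number of such pairings is at most
$$\frac{(4d^2n)^{\ell t}}{t!}\cdot
\frac{(2dn)^{2(m-\ell t)}}{(m-\ell t)!}
\leq\frac{e^{O(n)}n^m}{t!}.$$
Always $I(\omega)\leq e^{O(n)}$, while the sum (\ref{total}) is at least
$e^{-O(n)}n^m$. So these pairings contribute less than half of it.
Dividing by (\ref{pairings}), we find among the others one with
$I(\omega)\gtrsim b_d^a\gtrsim b_d^n$.
\end{proof}

\head{From Orientations to Embeddings.}
Let $J=J(p)$ be the $m\times m$ Jacobian of the pinned system $\omega$.
For $p\in\Omega^A$, the eigenvalues of $J^*J$ lie in an interval $[0,K]$,
where $K$ depends only on $d$ and $\Omega$. We choose $K$ using only the
absolute values of the entries. Put
$$\Phi(p)=\prod_{uv\in\omega}\rho(q(p_u-p_v)).$$

The orientations index the terms in a Laplace expansion of $\det J$, and
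these terms may cancel. The next lemma controls the cancellation. It uses
the principle, familiar from the enumeration of spanning trees
\cite{Lyons}, that a regularized log-determinant is a local quantity.

\begin{lemma}\label{phases}
Fix $\delta>0$. For large $n$ there is a pairing with
$$\int_{\Omega^A}\det(\delta+J^*J)\,\Phi\,dp\ \gtrsim\ b_d^n.$$
\end{lemma}

\begin{proof}
Choose a polynomial $P$, of degree at most $g$, which is within $\eps$ of
$\log(\delta+x)$ on $[0,K]$. Choose $\theta$ with
$2d\theta\max_{[0,K]}|P|\leq\eps$, and take $\omega$ from Lemma
\ref{average}.

Multiply the block of $J$ in row $e$ and in the columns of $v$ by a
complex number $\zeta_{e,v}$ of modulus one, and call the result
$J_\zeta$. Expand $\det J_\zeta$ along the groups of $d$ columns. The
term of an orientation is, up to sign, the product of the $d\times d$
determinants appearing in $\kappa$, times the product of the $\zeta$'s at
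the tails. Distinct orientations give distinct monomials in $\zeta$.
(There are no loops, since $I(\omega)>0$.) Averaging over independent
uniform phases, we obtain
\begin{equation}\label{parseval}
I(\omega)=\int_{\Omega^A}\mathbb E_\zeta|\det J_\zeta|^2\,\Phi\,dp.
\end{equation}

A diagonal entry of $P(J_\zeta^*J_\zeta)$ at a vertex $v$ is a sum over
closed walks from $v$ with at most $g$ steps, pauses being allowed. A
step from $u$ to $u'$ along $e$ carries the phase
$\overline{\zeta_{e,u}}\,\zeta_{e,u'}$. If $v$ is not bad, such a walk
traces a tree. It then crosses each edge equally often in both
directions, and the phases cancel. The other diagonal entries, at most
$d\theta n$ in number, are bounded by $\max_{[0,K]}|P|$. So the traces of
$P(J_\zeta^*J_\zeta)$ and $P(J^*J)$ differ by at most $\eps n$, and
$$|\det J_\zeta|^2\leq\det(\delta+J_\zeta^*J_\zeta)
\leq e^{2\eps m+\eps n}\det(\delta+J^*J).$$
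Insert this in (\ref{parseval}).
\end{proof}

It remains to remove $\delta$. We do this by exchanging some edges of
$\omega$ for edges to the anchors. Add the anchors as pinned vertices,
and let $J_0$ be the Jacobian of the $(d+1)a$ edges joining them to the
free vertices. The identity $x_i=(p-o_0)\cdot x-(p-o_i)\cdot x$ shows
that all eigenvalues of $J_0^*J_0$ are at least $1/d$. By the
Cauchy-Binet formula,
$$\det(\delta+J^*J)\leq\det(d\delta J_0^*J_0+J^*J)
=\sum_F(d\delta)^{j}\,|\det Df_F|^2.$$
Here $F$ runs over the pinned systems obtained from $\omega$ by deleting
some number $j=j(F)$ of edges and adding $j$ anchor edges, and $f_F$ is
the map of $F$.

On $\Omega^A$, the factors of $\Phi$ belonging to deleted edges are at
most $\max\rho$, and the squared lengths of the anchor edges lie in a
fixed disc. So (\ref{area}) and Lemma \ref{unpin} give
$$\int_{\Omega^A}|\det Df_F|^2\,\Phi\,dp
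\leq K_1^{\,j}\deg f_F\leq K_1^{\,j}\,C_d(n+2d+2),$$
where $K_1$ depends only on $d$, $\rho$ and $\Omega$. Now take
$\delta=\eps^2/(dK_1)$ in Lemma \ref{phases}. Then
$$b_d^n\lesssim C_d(n+2d+2)\sum_j\binom mj\binom{(d+1)a}{j}\eps^{2j}
\leq C_d(n+2d+2)\,(1+\eps)^{(2d+1)n}.$$
Letting $n\to\infty$ and then $\eps\to0$ gives
$\liminf C_d(n)^{1/n}\geq b_d$. This completes the proofs of Theorems
\ref{plane} and \ref{general}.

\subsection{Real Embeddings of Quadrangulations}

Four unit vectors in $\R^2$ with sum zero form two opposite pairs, and
there are three ways to pair them. We use this to carry out the recursion
of Lemma \ref{martin} over the reals.

\head{Flows.}
Let $H$ be a network. Prescribe a unit vector at each input, no two of
them parallel or perpendicular. Prescribe also a length for each edge,
equal to $1$ on the edges at inputs. A {\it flow} assigns to each
oriented edge a vector $z_e\in\R^2$ of the prescribed length, which
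changes sign with the orientation. The vectors leaving a node must add up
to zero, and the vector leaving an input must be the prescribed one.

If a flow exists, then no edge joins two inputs, so with $k$ nodes these
conditions are $4k$ real equations in $4k$ unknowns. A flow is
{\it regular} if the linearized equations have only the zero solution. It
is {\it spread} if the vectors on distinct edges are never parallel or
perpendicular.

\begin{prop}\label{flows}
If $T(H^\circ)>0$, then for suitable lengths $H$ has at least
$T(H^\circ)$ regular flows.
\end{prop}

\begin{proof}
Take a spanning tree of $H^\circ$ rooted at the output vertex. Number the
nodes $v_1,\dots,v_k$ so that children precede their parents, and let
$e_i$ be the edge from $v_i$ to its parent. A network of {\it stage $j$}
is one obtained from $H$ by splitting $v_1,\dots,v_j$ in this order, each
having no loop when its turn comes. These splittings do not touch the
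edges $e_i$ with $i>j$.

We prove the following by downward induction on $j$. There are
$\eps_{j+1},\dots,\eps_k>0$ such that every network $H'$ of stage $j$ has
at least $M(H')$ regular spread flows, when $e_i$ has length $1+\eps_i$
for $i>j$ and all other edges have length $1$. The case $j=0$ and Lemma
\ref{martin}(c) give the proposition.

For $j=k$, either $M(H')=0$, or every edge joins an input to an output.
In the second case $M(H')=1$, and the unique flow is regular and spread.

Assume the statement for $j$, and let $H'$ have stage $j-1$. By Lemma
\ref{martin}(a) we may assume that $v_j$ has no loop. First put
$\eps_j=0$, so that the four edges at $v_j$ have length $1$. In each
splitting of $v_j$ they merge into two distinct edges. A regular spread
flow on the split network thus gives a flow on $H'$, in which the vectors
leaving $v_j$ are
$$z_1=z,\quad z_2=-z,\quad z_3=w,\quad z_4=-w,$$
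with $z,w$ neither parallel nor perpendicular. We number them so that
$z_1$ belongs to $e_j$. The flow determines the splitting, so by Lemma
\ref{martin}(b) we get at least $M(H')$ distinct flows.

These flows are regular. In a solution of the linearized equations,
$\dot z_1+\dot z_2=-(\dot z_3+\dot z_4)$ is perpendicular to both $z$ and
$w$, and hence is zero. The solution therefore comes from the split
network, and vanishes. By the implicit function theorem, the flows
persist, distinct and regular, for small $\eps_j>0$.

We check that they become spread. At $\eps_j=0$ the only offending pairs
are $z_1,z_2$ and $z_3,z_4$, so it suffices to show that these cease to
be parallel. Now $|z_1|\neq|z_2|$, so
$$z_1+z_2=-(z_3+z_4)\neq0.$$
The unit vectors $z_3,z_4$ are thus nearly but not exactly opposite, and
are not parallel. Also $z_3+z_4\perp z_3-z_4$. If $z_1$ and $z_2$ were
parallel, we would get $z_1\perp z_3-z_4$. This is impossible, as these
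vectors are close to $z$ and $2w$. There are finitely many networks and
flows, so one $\eps_j$ serves for all of them.
\end{proof}

Consider a graph dividing a disc into quadrilaterals. Its dual is a
network, with a node for each quadrilateral and a terminal for each
boundary edge. Declare half of the terminals to be inputs. Given a
placement of the graph in $\R^2$, assign to the dual edge leaving a face
the vector of the side it crosses, taken in the counterclockwise order of
that face in the disc. Since the disc is simply connected, this
identifies flows with placements, up to translation, in which the edges
have the given lengths and the input edges are the given vectors.

As a first application, the bound of Proposition \ref{treebound} is
attained by real embeddings for a large class of graphs.

\begin{cor}
Let $G$ be obtained from a simple plane graph whose faces are all
$4$-cycles by adding a diagonal in one face. Then $G$ is a Laman graph,
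and for suitable generic lengths all its complex embeddings are real.
\end{cor}

\begin{proof}
The plane graph is bipartite with $2n-4$ edges, and any $k\geq3$ of its
vertices span at most $2k-4$ edges. So $G$ is a Laman graph. Let $abcd$
be the face and $ac$ the diagonal. Pinning $a,b,c$, in one of two mirror
positions, gives $0<c_2(G)\leq2T(\Gamma)$. Let $H$ be the dual of the
complementary disc, with inputs $ab$ and $bc$. Then $H^\circ$ is the
planar dual of $\Gamma$, so $T(H^\circ)=T(\Gamma)$. Proposition
\ref{flows} and reflection give $2T(\Gamma)$ regular real embeddings.
\end{proof}

\head{The Square Grid.}
Take the grid of $L\times L$ squares, with $L\geq3$. Its dual network has
$N=L^2$ nodes and $4L$ terminals. To count tree partitions we use the
following result.

\head{Gurvits's Theorem} (\cite{Gur}). Let $\Pi(x_1,\dots,x_m)$ be a
homogeneous polynomial of degree $m$, with nonnegative coefficients and
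of degree at most two in each variable. Suppose that $\Pi(x)\neq0$
whenever all $x_i$ have positive real part. Then the coefficient of
$x_1\cdots x_m$ is at least
$$2^{-m}\inf_{x>0}\frac{\Pi(x)}{x_1\cdots x_m}.$$

\begin{lemma}\label{grid}
The $2L$ inputs can be chosen so that
$T(H^\circ)\geq\bigl(\frac14e^{8\mathsf G/\pi}\bigr)^{N-o(N)}$.
\end{lemma}

\begin{proof}
Join opposite terminal edges of the network. This gives the $L\times L$
torus graph, with $2N$ edges, of which $2L$ are the new {\it seam} edges.
For an edge $e=uv$ put $a_e={\bf e}_u+{\bf e}_v\in\R^N$ if $e$ is a seam
edge, and $a_e={\bf e}_u-{\bf e}_v$ otherwise. Let
$$\Psi(x)=\det\Bigl(\sum_ex_ea_ea_e^T\Bigr)
=\sum_{|B|=N}\det(a_e:e\in B)^2\prod_{e\in B}x_e.$$
The coefficient of $B$ is nonzero exactly when every component of the
spanning subgraph $B$ has a single cycle, and this cycle has an odd
number of seam edges. It is then $4^c$, where $c$ is the number of
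components.

The matrix $\sum a_ea_e^T$ is the Laplacian with antiperiodic boundary
conditions. Its eigenvalues are
$$4-2\cos\frac{(2j+1)\pi}{L}-2\cos\frac{(2l+1)\pi}{L}>0,
\qquad0\leq j,l<L.$$
Hence
$$\frac1N\log\Psi(1,\dots,1)\longrightarrow
\frac1{4\pi^2}\int_0^{2\pi}\!\!\int_0^{2\pi}
\log(4-2\cos s-2\cos t)\,ds\,dt=\frac{4\mathsf G}{\pi},$$
the classical spanning tree constant of the square lattice (see
\cite{Lyons}).

Moving the seams amounts to changing signs of basis vectors. So $\Psi$ is
invariant under the translations and the diagonal reflection of the
torus, which act transitively on the edges. If $B$ is drawn with
probability proportional to its coefficient, each edge therefore lies in
$B$ with probability $\frac12$. The weighted arithmetic-geometric mean
inequality gives $\Psi(x)\geq\Psi(1,\dots,1)\prod_ex_e^{1/2}$ for $x>0$.
If all $x_e$ have positive real part, then $\sum x_ea_ea_e^T$ has
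positive definite real part, and $\Psi(x)\neq0$. By Gurvits's theorem,
the coefficient of $\prod_ex_e$ in $\Psi^2$ is at least
$4^{-N}\Psi(1,\dots,1)^2$.

This coefficient is a sum over partitions $(B,B')$ of the edges into two
subgraphs of the kind described above. Each term is at most $4^{2L}$,
since every component contains a seam edge. For each partition, orient
$B$ and $B'$ so that every node has one outgoing edge in each. Cut every
seam edge, and declare the half at its tail an output and the half at its
head an input. Following the edges of $B$ from any node leads to an
output, and the same holds for $B'$. So $B$ and $B'$ become complementary
spanning trees of $H^\circ$, from which they can be recovered. At most
$2^{2L}$ sets of inputs arise in this way. For one of them,
$$T(H^\circ)\geq8^{-2L}\,4^{-N}\,\Psi(1,\dots,1)^2.\qedhere$$
\end{proof}

\head{Bracing the Boundary.}
Choose the inputs by Lemma \ref{grid} and the lengths by Proposition
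\ref{flows}, and pin one vertex of the grid. We get $T(H^\circ)$
placements of the grid. It remains to enforce the directions of the input
edges by bars, which we do with the classical double parallelogram
linkage.

Let $uv$ be an input edge, with prescribed vector $p_v-p_u=w$. Pin two
new vertices $a,b$ with $p_b-p_a=w$, so that $(p_u-p_a)\cdot w\neq0$ in
each of our placements. Add two free vertices $u',v'$, an edge $u'v'$ of
length $1$, and edges $au'$, $bv'$, $u'u$, $v'v$ of a common length
$\ell$. For large $\ell$ each placement extends: put $u'$ at distance
$\ell$ from both $a$ and $u$, and put $p_{v'}=p_{u'}+w$. Moreover, no two
of the vectors $w$, $p_{u'}-p_a$, $p_u-p_{u'}$ are parallel.

Doing this for all the inputs gives a pinned system with $L^2+6L$ free
vertices and $2L^2+12L$ edges. We claim that the extended placements are
regular. In an infinitesimal motion, $\dot p_{v'}-\dot p_{u'}$ is
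perpendicular to both $w$ and $p_{u'}-p_a$, so it vanishes. Then
$\dot p_v-\dot p_u$ is perpendicular to both $w$ and $p_u-p_{u'}$, so it
vanishes too. The input vectors are thus stationary. As the flow is
regular and one grid vertex is pinned, the whole grid is stationary.
Finally $\dot p_{u'}$ is perpendicular to $p_{u'}-p_a$ and to
$p_u-p_{u'}$, so $\dot p_{u'}=\dot p_{v'}=0$.

The system has $L^2+O(L)$ vertices. Given $n$, we apply Lemma
\ref{unpin} with $L=\sqrt n-O(1)$ and obtain
$$R_2(n)\geq\bigl(\tfrac14e^{8\mathsf G/\pi}\bigr)^{n-o(n)}.$$
This proves Theorem \ref{real}.

\end{document}
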